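\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\QQ{\mathbb Q}\newcommand\RR{\mathbb R}\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}\newcommand\PP{\mathbb P}\newcommand\Ad{\mathbb A}
\newcommand\fa{\mathfrak a}\newcommand\fb{\mathfrak b}\newcommand\fc{\mathfrak c}
\newcommand\fd{\mathfrak d}\newcommand\fe{\mathfrak e}\newcommand\fA{\mathfrak A}
\newcommand\Ms{\mathcal M}\newcommand\Rs{\mathcal R}\newcommand\Cs{\mathcal C}
\newcommand\Qs{\mathcal Q}\newcommand\Ns{\mathcal N}\newcommand\tC{\widetilde C}
\newcommand\eps{\varepsilon}\newcommand\fin{\mathrm{fin}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\rk}{rk}
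\begin{document}
\title{Integral points on nonsplit weak del Pezzo pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture for integral points on the blow-up of a quadric surface of Picard rank one over $\QQ$ in any finite set of closed points of a conic. This covers the quartic del Pezzo surfaces with a single node and nonsquare discriminant, with each nonzero admissible boundary, as well as surfaces of unbounded Picard rank. The leading constant involves a Brauer--Manin obstruction. When the boundary has no real point, the proof rests on a nonabelian analogue of Hooley's theorem on roots of polynomial congruences.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture predicts the number of rational points of bounded height on a del Pezzo surface. Its counterpart for integral points grew out of the volume asymptotics of Chambert-Loir and Tschinkel~\cite{CLT10}. It was corrected by Wilsch~\cite{Wil} and given a general form, including the Brauer group, by Santens~\cite{San}. Derenthal and Wilsch~\cite{DW} proposed to study it on \emph{weak del Pezzo pairs}: smooth projective surfaces $S$ with a strict normal crossings divisor $D$ such that $-K_S-D$ is big and nef. They listed the possible $D$ on weak del Pezzo surfaces of degree at most $4$ and counted the integral points on one quartic surface.

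The known results for surfaces are of two kinds. If a group acts with a dense orbit, harmonic analysis or dynamics applies~\cite{DRS,EM,BR,CLT12,San}. Otherwise, universal torsors have been used for individual split surfaces of degree $4$ or $5$~\cite{DW,Ort,BDOW,BD}. A singular quartic del Pezzo surface with general coefficients is of neither kind: it has one node, its automorphism group is finite, and it is not split.

We prove the conjecture for these surfaces, as the case $n=4$ of a family of surfaces of degree $8-n$ with $n$ arbitrary. The family shows two phenomena that are absent from the split examples. A Brauer--Manin obstruction can enter the leading constant, and the boundary can have no real points. In the latter situation the real locus is compact, and the integral points turn out to be equidistributed on it.

\subsection{The counting problem}

Let $q(x)=\langle x,x\rangle$ be a nondegenerate ternary quadratic form over $\QQ$ such that $\Delta=-\det q$ is \emph{not a square}. Let $X\subset\PP^3$ be the quadric $q(x)=w^2$, let $C=\{w=0\}$, and let $V=X\setminus C$ be the affine quadric $q(x)=1$. We assume that there is a point $o\in V(\QQ)$, which is a local condition by Hasse--Minkowski.

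Let $Z=Z_1\cup\dots\cup Z_r$ consist of $r\ge1$ distinct closed points of $C$, with residue fields $K_i$ of degrees $n_i$, and put $n=\sum n_i$. Let $S\to X$ be the blow-up in $Z$, with exceptional divisors $E_i$, and let $\tC$ be the strict transform of $C$. We consider three cases.
\begin{enumerate}
\item The form $q$ is indefinite, and $D=\tC$.
\item We have $n_1=1$, and $D=\tC+E_1$. Here we choose coordinates with $q=x_1x_3+\kappa x_2^2$ and $Z_1=(1:0:0)$.
\item The form $q$ is positive definite, $n\ge3$, and $D=\tC$.
\end{enumerate}
Put $U=S\setminus D$ and $I=\{i\mid E_i\not\subset D\}$. The condition $n\ge3$ in case 3 is necessary. For $n=2$, a linear form vanishing on $Z$ is a regular function on $U$ that is bounded on $U(\RR)$, so the integral points lie on finitely many curves.

Let $\Omega=\prod_p\Omega_p$, where $\Omega_p\subset U(\QQ_p)$ is compact open and equals $\mathcal U(\ZZ_p)$ for almost all $p$, for some model $\mathcal U$ of $U$. For $x\in V(\QQ_v)$, put $H_v(x)=\|(x,1)\|_v$ in cases 1 and 3, and $H_v(x)=\|(x_2,x_3,1)\|_v$ in case 2. Here $\|\cdot\|_p$ is the maximum norm and $\|\cdot\|_\infty$ is any norm. The height $H=\prod_vH_v$ is log-anticanonical (Lemma~\ref{lem:pairs}). For a continuous function $f\ge0$ on $X(\RR)$, we study
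\[
N(B)=\sum_{x\in V(\QQ)\cap\Omega,\ H(x)\le B}f(x).
\]

Let $\omega=dx/dq$ be the Leray form on $V$, and put
\[
\tau_p=|\omega|_p/H_p,\qquad \tau_\fin=\prod_p(1-1/p)^{|I|}\tau_p,
\]
the product being ordered by the size of $p$. The remaining data are as follows.
\begin{enumerate}
\item Here $b=r+1$ and $\int f\,d\tau_\infty=\lim_{R\to\infty}R^{-1}\int_{H_\infty\le R}f|\omega|$, and $\alpha$ is the volume of
\[
\Pi_1=\{t\in\RR_{\ge0}^r\mid t_1+\dots+t_r\le1,\ \ 2t_i\le1\text{ if }n_i=1\}.
\]
\item Here $b=r+1$ and $\int f\,d\tau_\infty=4f(Z_1)/\|(1,0,0)\|_\infty$, and $\alpha$ is the volume of
\[
\Pi_2=\{t\in\RR_{\ge0}^r\mid t_2+\dots+t_r\le1,\ \ 2t_i\le1+t_1\text{ if }n_i=1\}.
\]
\item Here $b=r$, $\tau_\infty=|\omega|/H_\infty$, and $\alpha=1/(r-1)!$.
\end{enumerate}
Finally, consider the Hilbert symbols $\psi_v(x)=(\Delta,2+2\langle x,o\rangle)_v$. Suppose that $\sqrt\Delta\in K_i$ for all $i\in I$ and, in cases 1 and 2, that $\Delta>0$. Then the $\psi_p$ extend continuously to $U(\QQ_p)$ (Lemma~\ref{lem:brauer}), and we put $\beta=2$ and $\Omega'=\{x\in\Omega\mid\prod_p\psi_p(x_p)=1\}$. Otherwise, put $\beta=1$ and $\Omega'=\Omega$.

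\begin{theorem}\label{thm:main}
In all three cases, as $B\to\infty$,
\[
N(B)=(c_\infty c_\fin+o(1))B(\log B)^{b-1},\qquad c_\infty=\alpha\int f\,d\tau_\infty,\qquad c_\fin=\beta\,\tau_\fin(\Omega').
\]
\end{theorem}

As $f$ and $\Omega$ are arbitrary, this is an equidistribution theorem. In particular, $V(\QQ)\cap\Omega$ is dense in $\Omega'$.

For example, let $F$ be an integral ternary form of any degree $d\ge2$ whose zero locus meets $C$ transversally in $Z$. Then Theorem~\ref{thm:main} counts the primitive integer solutions of
\[
q(x)=w^2,\qquad w\mid F(x),\qquad w>0.
\]
For the sum of three squares, it shows that the rational points $x/w$ of the unit sphere with $w\mid F(x)$, ordered by $w$, are equidistributed as soon as one of them exists.

\subsection{The expected asymptotic formula}\label{sec:expected}

We recall the prediction of~\cite{CLT10,Wil,San}, in the notation of~\cite{DW}. The real Clemens complex of $D$ has a unique maximal face $A$, with $|A|=1,2,0$ in our three cases. Let $U_A$ be the union of $U$ and the components in $A$.

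The expected exponent is $b=\rk\Pic U+|A|$. The constant $\alpha$ should be the volume of $\{t\in(\Eff U_A)^\vee\mid\langle t,-K_S-D\rangle=1\}$. The measure $\tau_\infty$ should be the residue measure on the stratum of $A$, normalized by $2^{|A|}$, and $\tau_\fin$ should be the Tamagawa measure of the pair. Finally, let $\mathfrak B$ consist of the algebraic Brauer classes on $U$ whose base change to $\RR$ extends to $U_A$, modulo constants. Then $\beta$ should be $|\mathfrak B|$, and the measures should be restricted to the Brauer--Manin set of $\mathfrak B$.

By the \emph{discriminant} of a nodal quartic del Pezzo surface we mean that of the quadric obtained by projecting from the node.

\begin{theorem}\label{thm:abstract}
The exponent and the constants in Theorem~\ref{thm:main} are the expected ones. In particular, consider a quartic del Pezzo surface over $\QQ$ with a smooth rational point, exactly one singularity, of type $\mathbf A_1$, and nonsquare discriminant. Then the expected formula holds for every $D\ne0$ that makes its minimal desingularization a weak del Pezzo pair.
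\end{theorem}

The hypothesis on $\Delta$ is used throughout. We make no claim for square $\Delta$, for smooth quartic surfaces, or for cubic surfaces.

\subsection{Strategy of the proof}

For $n\ge3$, no connected group acts nontrivially on $(S,D)$. However, $\Omega$ is essentially a union of translates $g_\fa\Ms$ of one compact set under the adelic points of $G=\mathrm{SO}(q)$, where $\fa$ runs through the points of $Z$ modulo varying integers (Sections~\ref{sec:pairs} and~\ref{sec:adelic}). Classically, $g_\fa\ZZ^3$ is a Kneser neighbor of $\ZZ^3$, and we must count its vectors with $q(x)=1$. This replaces the universal torsor.

In Section~\ref{sec:counting}, we treat cases 1 and 2 by mixing, following Eskin and McMullen~\cite{EM}. The count has to be uniform up to the exact depth in the cusp at which the vectors disappear; compare Str\"ombergsson~\cite{Str} for horocycles. This depth produces the facets of $\Pi_1$ and $\Pi_2$ attached to rational points of $Z$.

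In case 3, each lattice has only $O(1)$ such vectors, so we need the lattices themselves to equidistribute. They are very sparse: at most $n$ of the $p+1$ neighbors at $p$ occur. The abelian model for this statement is Hooley's theorem~\cite{Hoo} on roots of polynomial congruences, extended in~\cite{KS}. Its proof factors Weyl sums by the Chinese remainder theorem, which is not available here. In Section~\ref{sec:neighbors}, we combine Ramar\'e's identity, as used in~\cite{MR}, with a large deviation bound, Hecke operators, and the collision count behind Gallagher's larger sieve~\cite{Gal}.

In Section~\ref{sec:constant}, we deduce Theorem~\ref{thm:abstract}.

\section{The weak del Pezzo pairs}\label{sec:pairs}

Let $\ell$ be the pullback of the hyperplane class. Then $\tC=\ell-\sum E_i$ and $-K_S=\ell+\tC$.

\begin{lemma}\label{lem:pairs}
The pair $(S,D)$ is weak del Pezzo, $H$ is log-anticanonical, and $\ell,E_1,\dots,E_r$ is a basis of $\Pic S$. Every negative curve on $S_{\overline\QQ}$ is $\tC$, a component of some $E_i$, or the strict transform of a line through a point of $Z$.
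\end{lemma}
\begin{proof}
The class $-K_S-D$ is $\ell$ or $\ell-E_1$. It defines the birational morphism to $X$ or the projection from $Z_1$ to $\PP^2$, respectively. The Galois group swaps the rulings of $X$, so $\Pic X=\ZZ\ell$. A negative curve $\Gamma\ne\tC$ has $\ell.\Gamma\le-K_S.\Gamma\le1$ by adjunction.
\end{proof}

\begin{lemma}\label{lem:quartic}
Each pair in the second part of Theorem~\ref{thm:abstract} falls under one of our cases, with $n=4$.
\end{lemma}
\begin{proof}
In suitable coordinates $(x:w:u)$, the node is $(0:0:1)$ and the equations are $q(x)=aw^2$ and $wu=F(x)$, with $q$ nondegenerate. Since there is no other singularity, $a\ne0$ and $Z=\{q=F=0\}$ is reduced. We may take $a=1$, and the desingularization is $S$. By~\cite[Theorem~10]{DW}, a nonzero boundary is $\tC$, or a $(-1)$-curve together with $\tC$ if they meet. That $(-1)$-curve must be defined over $\QQ$, and no line of $X$ is. So it is some $E_i$ with $n_i=1$.
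\end{proof}

Let $\chi$ be the character of $\QQ(\sqrt\Delta)$. Fix a finite set of primes $\Sigma\ni2$ such that the following holds for $p\notin\Sigma$: the form $q$ is unimodular, $o\in V(\ZZ_p)$, the closure of $Z$ over $\ZZ_p$ is \'etale, and $\Omega_p$ comes from the blow-up of this closure. By finiteness of the class number, we may also assume
\begin{equation}\label{eq:class}
G(\Ad)=G(\QQ)G(\RR)G(\QQ_\Sigma)K^\Sigma,\qquad K^\Sigma=\prod_{p\notin\Sigma}G(\ZZ_p).
\end{equation}
For any $p$ and $z\in Z_i(\QQ_p)$ with $i\in I$, choose linear coordinates in which
\[
q=u_1u_3+\kappa_zu_2^2,\qquad z=(1:0:0),
\]
over $\ZZ_p$ if $p\notin\Sigma$. Then $\kappa_z/\Delta$ is a square, and $u_3$ is proportional to $\langle\cdot,z\rangle$. Define $g_z\in G(\QQ_p)$ by $g_z(u_1,u_2,u_3)=(u_1/p,u_2,pu_3)$. If $p\notin\Sigma$, we call $z$ a \emph{prime of $Z_i$} of norm $Nz=p$. These correspond to primes of degree one of $K_i$.

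\begin{lemma}\label{lem:local}
For every $p$, each set $\{x\in\Omega_p\cap V(\QQ_p)\mid H_p(x)=p^j\}$ is compact open and is covered by $O_p(1)$ translates under $G(\QQ_p)$ of a compact set independent of $j$. For $p\notin\Sigma$, put $V_z=\{x\in V(\ZZ_p)\mid |u_1|=1\}$. Then
\[
\Omega_p\cap V(\QQ_p)=V(\ZZ_p)\sqcup\bigsqcup_{Nz=p}\ \bigsqcup_{j\ge1}g_z^jV_z,
\]
and $H_p=p^j$ on $g_z^jV_z$. The $|\omega|_p$-volumes of $V(\ZZ_p)$ and $V_z$ are $1+\chi(p)/p$ and $1-1/p$.
\end{lemma}
\begin{proof}
The functions $u_2/u_1$ and $1/u_1$ are local coordinates on $X$ at $z$, and the second defines $C$. Hence $u_2$ and $1/u_1$ are coordinates on $U$ along the exceptional curve. Outside a compact subset of $V(\QQ_p)$, a point of $\Omega_p$ therefore has $u_2$ bounded and $|u_1|\asymp H_p$ for some $z$. This proves the first claim.

For $p\notin\Sigma$, the same charts work over $\ZZ_p$. So a point outside $V(\ZZ_p)$ lies in $\Omega_p$ exactly when $|u_1|=p^j>1$ and $|u_2|\le1$ for some $z$, and then $|u_3|\le p^{-j}$. In case 2, the value of $H_p$ uses $z\not\equiv Z_1\bmod p$. The volumes follow by counting points over $\FF_p$.
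\end{proof}

\section{Passage to an adelic quotient}\label{sec:adelic}

Equip $[G]=G(\QQ)\backslash G(\Ad)$ with its invariant probability measure, and let $\nu$ be the spinor norm. A \emph{character} of $[G]$ is a function $\xi\circ\nu$, where $\xi$ is an id\`ele class character with $\xi^2=1$. Write $\Phi^\flat$ for the projection of $\Phi\in L^2([G])$ to the closed span of the characters, and $L^2_0$ for the orthogonal complement.

The group $G$ is an inner form of $\mathrm{PGL}_2$. We use two standard consequences of the Jacquet--Langlands correspondence and the Gelbart--Jacquet bound~\cite{JL,GJ}; see also~\cite{CHH,COU}.
\begin{itemize}
\item[(S1)] For $p\notin\Sigma$, the average $T_p$ over the $p+1$ Hecke neighbors has norm at most $2p^{-1/4}$ on the $G(\ZZ_p)$-invariant functions in $L^2_0$.
\item[(S2)] If $q$ is indefinite, there is $\delta_0\in(0,1)$ such that $\langle g\Phi,\Phi\rangle\ll\|g\|^{-\delta_0}$ for $g\in G(\RR)^0$, uniformly for $\Phi\in L^2_0$ whose derivatives along $G(\RR)$ of orders $0,1,2$ are bounded by $1$.
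\end{itemize}

For a bounded measurable function $\varphi$ of compact support on $V(\Ad)$, put
\[
\Theta_\varphi(g)=\sum_{x\in V(\QQ)}\varphi(g^{-1}x).
\]
Let $\mu=\prod_v|\omega|_v$, again ordered by size, and $\psi=\prod_v\psi_v$. The density $1+\psi$ below is that of Borovoi and Rudnick~\cite{BR}.

\begin{lemma}\label{lem:mean}
We have $\Theta_\varphi^\flat(g)=\int\varphi\,d\mu+\chi(\nu(g))\int\varphi\psi\,d\mu$.
\end{lemma}
\begin{proof}
By Witt's theorem, $G$ is transitive on $V$ over $\QQ$, over each $\QQ_v$, and over $\ZZ_p$ for $p\notin\Sigma$. The stabilizer $G_o$ is the norm one torus of $\QQ(\sqrt\Delta)$, and its spinor norms are the norms from this field. Thus $\xi\circ\nu$ is trivial on $G_o(\Ad)$ exactly for $\xi\in\{1,\chi\}$. The product of the reflections in $x+o$ and $o$ maps $o$ to $x$ and has spinor norm $2+2\langle x,o\rangle$, so $\psi_v(go)=\chi_v(\nu(g))$. Now unfold $\int\Theta_\varphi\cdot\xi\circ\nu$. Both $G$ and $G_o$ have Tamagawa number $2$~\cite{Weil}, and $\mu$ is the quotient of their Tamagawa measures.
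\end{proof}

Let $|\cdot|$ be a norm on $\RR^3$. For $v\in C(\QQ)$, represented by a vector, put
\[
\lambda_g(v)=|g_\infty^{-1}v|\prod_p\|g_p^{-1}v\|_p,\qquad h(g)=\max\Bigl(1,\sup_{v\in C(\QQ)}\lambda_g(v)^{-1}\Bigr).
\]
By Mahler's criterion, the sets $\{h\le Y\}$ are relatively compact in $[G]$.

\begin{lemma}\label{lem:packing}
Let $\Ms\subset V(\Ad_\fin)$ be compact. Uniformly in $g\in G(\Ad)$ and $R\ge1$, the number of $x\in V(\QQ)$ with $g^{-1}x\in\{|\cdot|\le R\}\times\Ms$ is $O(R)$, and it is $O(1)$ if $q$ is definite. It vanishes unless $h(g)\ll R$.
\end{lemma}
\begin{proof}
The quotient $G_o(\QQ)\backslash G_o(\Ad)$ is compact. So for fixed $\varphi$, the locally bounded function $\Theta_\varphi$ has compact support in $[G]$, and it is bounded. This settles the definite case. Otherwise, choose real coordinates with $q=\pm(y_1^2+y_2^2-y_3^2)$. Let $k_\theta$ be the rotations in $(y_1,y_2)$ and $a_t$ the hyperbolic rotations in $(y_1,y_3)$, and let $x_*$ be $(1,0,0)$ or $(0,0,1)$ according to the sign. Then
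\begin{equation}\label{eq:polar}
V(\RR)=\{\pm k_\theta a_tx_*\mid t\ge0\},\qquad|\omega|=(c+o(1))e^t\,d\theta\,dt\quad(t\to\infty).
\end{equation}
Since $a_{-t}k_\theta a_t$ is bounded for $|\theta|\le e^{-t}$, the set $\{|x|\le R\}$ is covered by $O(R)$ translates of a fixed compact set.

For $v\in C(\QQ)$, the nonzero values of $q$ on $v^\perp$ lie in $\Delta\QQ^{\times2}$. Hence $\langle x,v\rangle\ne0$, and the product formula gives $R\lambda_g(v)\gg1$.
\end{proof}

Let $\fA$ be the set of formal products $\fa=\prod z^{j_z}$ of primes of the $Z_i$, $i\in I$, involving at most one $z$ of each norm. Put $g_\fa=\prod g_z^{j_z}$. Write $N\fa=\prod_{i\in I}N_i\fa$ for the norm, split according to the $Z_i$, and let $A(Y)=\#\{\fa\mid N\fa\le Y\}$. Put
\[
T_0=\exp((\log B)^{1/4}),\qquad T_1=\exp((\log B)^{1/2}),
\]
and let $\fc(\fa)$ be the part of $\fa$ composed of primes of norm at most $T_0$.

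Let $N_m(B)$ and $c_m$ be the contributions to $N(B)$ and $c_\fin$ of the points with $\prod_{p\in\Sigma}H_p=m$. Let $\Omega^{(m)}\subset\prod_{p\in\Sigma}\Omega_p$ be defined by the same condition, and let $K_\Sigma$ be a compact open subgroup of $G(\QQ_\Sigma)$ preserving it. Put
\[
\Ms_\fc=\Omega^{(m)}\times\prod_{z\mid\fc}V_z\times\prod_{p\notin\Sigma,\ p\nmid N\fc}V(\ZZ_p).
\]
This set is invariant under the group $K(\fc)$ of elements of $K_\Sigma K^\Sigma$ that reduce to some $\mathrm{diag}(u,1,u^{-1})$ in the coordinates at $z$, for each $z\mid\fc$. The index of $K(\fc)$ is at most $(N\fc)^3$.

If $\Delta>0$ or $q$ is definite, then $\psi_\infty=1$, and we put $\iota=1$. Otherwise $\psi_\infty$ is odd, and we put $\iota=0$. Define
\[
\vartheta(\fa)=\prod_{p\mid N\fa}\frac{p-1}{p+\chi(p)},\qquad
\varrho(\fa)=\vartheta(\fc(\fa))\int_{\Ms_1}\bigl(1+\iota\chi(N\fa)\psi_\fin\bigr)\,d\mu_\fin .
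\]
As $\nu(g_z)=Nz$, Lemmas~\ref{lem:local} and~\ref{lem:mean} give
\begin{equation}\label{eq:flat}
\Theta^\flat_{\varphi_\infty\otimes1_{\Ms_{\fc(\fa)}}}(g_\infty g_\fa)=\varrho(\fa)\int\varphi_\infty|\omega|
\end{equation}
for $g_\infty\in G(\RR)^0$, provided that $\iota=1$ or $\varphi_\infty$ is even.

\begin{lemma}\label{lem:sums}
Put $t_i(\fa)=\log N_i\fa/\log B$. For a polytope $\Pi\subset\RR_{\ge0}^I$,
\[
\sum_{t(\fa)\in\Pi}\frac{\varrho(\fa)}{N\fa}=(mc_m\vol\Pi+o(1))(\log B)^{|I|}.
\]
If $I\ne\emptyset$ and $Y\asymp B$, then
\[
\sum_{N\fa\le Y}\varrho(\fa)=\Bigl(\frac{mc_m}{(|I|-1)!}+o(1)\Bigr)Y(\log Y)^{|I|-1}.
\]
The same holds with $1$ in place of $\varrho$ and a positive constant in place of $mc_m$. In all these sums, the terms with $N\fc(\fa)>T_1$ are absorbed by the error term.
\end{lemma}
\begin{proof}
We may replace $\vartheta(\fc(\fa))$ by $\vartheta(\fa)$, as they differ by $O(T_0^{-1}\log B)$. Comparing Euler factors, $\sum\vartheta(\fa)\prod_i(N_i\fa)^{-s_i}$ is $\prod_{i\in I}\zeta_{K_i}(s_i)$ times a series that converges absolutely for $\Re s_i>1/2$. Counting ideals thus gives both formulas for the weight $\vartheta$, with the constant
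\[
\prod_p\Bigl(1-\frac1p\Bigr)^{|I|}\Bigl(1+\frac{n(p)}{p+\chi(p)}\Bigr),
\]
where $n(p)$ is the number of primes $z$ of norm $p$. The weight $1$ is treated alike. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:taup}
\tau_p(\Omega_p)=1+\frac{\chi(p)+n(p)}p=\Bigl(1+\frac{\chi(p)}p\Bigr)\Bigl(1+\frac{n(p)}{p+\chi(p)}\Bigr)\qquad(p\notin\Sigma).
\end{equation}
If $\sqrt\Delta\in K_i$ for all $i\in I$, then $\chi(N\fa)=1$ for all $\fa$, and $\psi_p=1$ on $\Omega_p$ for $p\notin\Sigma$. Otherwise, twisting by $\chi(N\fa)$ replaces some $\zeta_{K_i}$ by the $L$-function of a nontrivial Hecke character, and the twisted sums are of smaller order. In both situations we obtain $mc_m$. The last claim follows from $\sum_{N\fa\le Y}\log N\fc(\fa)\ll A(Y)\log T_0$ and partial summation.
\end{proof}

After rescaling the norm, we may assume $H_\infty\ge1$. Let $\Rs(R)=\{x\in V(\RR)\mid H_\infty(x)\le R\}$, with the additional condition $|x_3|\ge1/B$ in case 2. Put $R_\fa=B/(mN\fa)$. From now on, $\fa$ is restricted to $R_\fa\ge1$ whenever $R_\fa$ appears.

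\begin{lemma}\label{lem:param}
Uniformly in $m$, we have $N_m(B)\ll m^{-1}B(\log B)^{b-1}$. For fixed $m$,
\[
N_m(B)=\sum_\fa\Theta_{f1_{\Rs(R_\fa)}\otimes1_{\Ms_{\fc(\fa)}}}(g_\fa)+o(B(\log B)^{b-1}).
\]
\end{lemma}
\begin{proof}
In case 2, a rational point of $g_\fa\Ms_1$ has $x_3\ne0$, with denominator at most $mN\fa\le B$. So the condition $|x_3|\ge1/B$ is automatic. By Lemma~\ref{lem:local}, the formula therefore holds exactly with $\Ms_\fa$ in place of $\Ms_{\fc(\fa)}$.

In case 2, put $d_s(x)=(e^sx_1,x_2,e^{-s}x_3)$. Then $\Rs(R)$ is covered by $O(\log B)$ sets $d_s\{|x|\ll R\}$. By Lemmas~\ref{lem:local} and~\ref{lem:packing}, the term of $\fa$ is $O(R_\fa)$, $O(R_\fa\log B)$, or $O(1)$ in the three cases, uniformly in $m$. This gives the upper bound.

It remains to count pairs $(x,\fa)$ with $g_\fa^{-1}x\in\Rs(R_\fa)\times\Ms_1$ that fail the condition $V_z$ for some $z\mid\fa$ with $Nz>T_0$. Write $\fa=\fb z$. Then $g_\fb^{-1}x\in\Rs(R_\fb/T_0)\times\Ms_1$, and its coordinate $u_3$ at $z$ is divisible by $Nz$. There are $\ll B(\log B)^{O(1)}/T_0$ such pairs $(x,\fb)$. Represent $Z_i$ by an integral vector $z_i$ over $K_i$. Then $z$ divides $\fb$ or some $\langle x,z_i\rangle$. As $x$ has height $B^{O(1)}$, this leaves $O(\log B)$ choices for $z$, unless $\langle x,z_i\rangle=0$.

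The latter is impossible for $n_i=1$, as seen in Lemma~\ref{lem:packing}, and for $n_i\ge3$, as three points of a conic are not collinear. For $n_i=2$, it holds for at most two $x$. Such an $x$ is orthogonal to no other $z_j$, so $g_\fa^{-1}x\in\Ms_1$ forces $N\fa/N_i\fa\ll1$. These pairs number $O(B)$, which suffices because $b\ge2$ whenever some $n_i=2$.
\end{proof}

The sum of $1/m$ over integers composed of primes in $\Sigma$ converges. By dominated convergence, Theorem~\ref{thm:main} thus follows from
\begin{equation}\label{eq:goal}
N_m(B)=(c_\infty c_m+o(1))B(\log B)^{b-1}
\end{equation}
for each $m$. We fix $m$ from now on.

\section{Counting}\label{sec:counting}

In this section, $q$ is indefinite. We say that a function has \emph{level} $\Lambda$ if it is invariant under an open subgroup of $K_\Sigma K^\Sigma$ of index at most $\Lambda$. There is a unipotent group $(n_s)$ with $a_{-t}n_sa_t=n_{se^t}$ such that
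\begin{equation}\label{eq:limit}
a_{-t}k_{se^{-t}}a_t=n_s+O(e^{-2t})
\end{equation}
for bounded $s$, together with derivatives in $s$. For $v\in C(\QQ)$, let $g_\infty^{-1}v$ be proportional to $(\cos\theta_v,\sin\theta_v,1)$. For $v\ne v'$, the product formula for $\langle v,v'\rangle\ne0$ gives
\begin{equation}\label{eq:spacing}
\lambda_g(v)\lambda_g(v')|\theta_v-\theta_{v'}|^2\gg1,
\end{equation}
with distances taken in $\RR/2\pi\ZZ$. Hence $O(1+Y)$ points $v$ have $\lambda_g(v)\le Y$.

\begin{lemma}\label{lem:circle}
There is $c_1>0$ with the following property. Let $u$ be continuous on $\RR/2\pi\ZZ$, and let $\Phi$ be as in (S2) and of level $\Lambda$. Then
\[
\int u(\theta)\Phi(gk_\theta a_t)\,d\theta\to0\qquad\text{as }\ e^t/(\Lambda^{c_1}h(g))\to\infty,
\]
uniformly in $g$, in $\Phi$, and for $u$ in a bounded equicontinuous family.
\end{lemma}
\begin{proof}
For $t_0>0$, put $\Psi(y)=\int_0^1\Phi(yn_sa_{t_0})\,ds$. By (S2), $\|\Psi\|_2^2\ll e^{-\delta_0t_0}$. We use Margulis's thickening argument. If $g'\in G(\RR)$ is within $\eps$ of $1$, then $g'n_s=n_{s'}g''$, where $s\mapsto s'$ is $O(\eps)$-close to the identity in $C^1$, and $g''=1+O(\eps)$ lies in the opposite Borel subgroup. Also $a_{-t_0}g''a_{t_0}=1+O(\eps)$. So $\Psi$ is Lipschitz along $G(\RR)$, uniformly in $t_0$. Integrating $|\Psi|^2$ over a ball of radius $\asymp|\Psi(y)|$ gives
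\begin{equation}\label{eq:point}
|\Psi(y)|^5\ll_Y\Lambda e^{-\delta_0t_0}\qquad\text{for }h(y)\le Y.
\end{equation}

For $t'\ge0$, we have $\lambda_{gk_\theta a_{t'}}(v)\asymp\lambda_g(v)(e^{-t'}+e^{t'}|\theta-\theta_v|^2)$. This is below $1/Y$ only if $\lambda_g(v)\ll e^{t'}/Y$ and $|\theta-\theta_v|\ll(Ye^{t'}\lambda_g(v))^{-1/2}$. Summing dyadically with~\eqref{eq:spacing}, we get for $Y\ge1$
\begin{equation}\label{eq:nondiv}
\vol\{\theta\mid h(gk_\theta a_{t'})>Y\}\ll Y^{-1}+\bigl(h(g)/(Ye^{t'})\bigr)^{1/2}.
\end{equation}

Fix a large $Y$. Take $t_0=\delta_0^{-1}\log\Lambda+O_Y(1)$, so that~\eqref{eq:point} gives $|\Psi|\le1/Y$ on $\{h\le Y\}$. With $c_1=3/\delta_0$, we have $t-3t_0-\log h(g)\to\infty$. Shift $\theta$ by $se^{t_0-t}$ and average over $s\in[0,1]$. By~\eqref{eq:limit}, our integral becomes $\int u(\theta)\Psi(gk_\theta a_{t-t_0})\,d\theta+o(1)$. By~\eqref{eq:nondiv}, this is $O(Y^{-1})+o(1)$.
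\end{proof}

Call $F\colon\RR^3\to\RR_{\ge0}$ \emph{admissible} if it is measurable, even, bounded, of compact support, and continuous outside a closed set that meets the cone $q=0$ in a null set of the cone. Put $F_R(x)=F(x/R)$ and $\sigma(F)=\lim R^{-1}\int F_R|\omega|$. By~\eqref{eq:polar}, this is an integral over the cone.

\begin{prop}\label{prop:count}
Let $F$ be admissible, and let $\varphi$ be the indicator function of a subset of $\Ms_1$, of level $\Lambda$. Then $\Theta_{F_R\otimes\varphi}(g)=\Theta^\flat_{F_R\otimes\varphi}(g)+o(R)$ as $R/(\Lambda^{c_1}h(g))\to\infty$, uniformly in $g$ and $\varphi$.
\end{prop}
\begin{proof}
Approximate $F$ from above and below by continuous functions, discard $|x|\le\eps R$ by Lemma~\ref{lem:packing}, and treat the two signs in~\eqref{eq:polar} separately. This allows us to replace $F_R$ by the function $k_\theta a_tx_*\mapsto u(\theta,t-\log R)$, where $u$ is continuous of compact support.

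Let $\varphi_0\ge0$ be smooth on $V(\RR)$, supported within $\eps$ of $x_*$, and of integral $1$. By~\eqref{eq:limit}, the translate of $k_{\theta+se^{-t}}a_{t+s'}x_*$ by $(k_\theta a_t)^{-1}$ tends to $n_sa_{s'}x_*$ as $t\to\infty$. The pair $(s,s')$ gives local coordinates at $x_*$, in which $|\omega|=ce^{s'}ds\,ds'$. So for large $t$, the kernel $\varphi_0((k_\theta a_t)^{-1}x)$ vanishes unless $(\theta,t)$ is within $O(\eps)$ of the polar coordinates of $x$. Its integral against $ce^td\theta\,dt$ is $1+O(\eps)$. Hence our function is uniformly close to
\[
x\mapsto\iint u(\theta,t-\log R)\,\varphi_0((k_\theta a_t)^{-1}x)\,ce^t\,d\theta\,dt
\]
if $\eps$ is small and $R$ is large. Both are supported in $|x|\ll R$, so Lemma~\ref{lem:packing} allows us to pass to the latter. For it, $\Theta-\Theta^\flat$ equals
\[
\iint u(\theta,t-\log R)\,\Phi(gk_\theta a_t)\,ce^t\,d\theta\,dt,\qquad\Phi=\Theta_{\varphi_0\otimes\varphi}-\Theta^\flat_{\varphi_0\otimes\varphi}.
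\]
By Lemma~\ref{lem:packing}, $\Phi$ and its derivatives are bounded independently of $\varphi$. Lemma~\ref{lem:circle} now gives $o(R)$.
\end{proof}

To treat both cases together, let $s$ range over $[0,2\log B]$ in case 2. In case 1, let $s=0$ and $d_s=1$, and read $\int ds$ as evaluation at $0$.

\begin{lemma}\label{lem:cusp}
Let $\eps>0$. Uniformly in $s$, the sum of $1/N\fa$ over those $\fa$ with $N\fa\le B$ for which some $v\in C(\QQ)\setminus Z$ has $\lambda_{d_sg_\fa}(v)<B^{-\eps}$ is $O(B^{-\eps/2})$.
\end{lemma}
\begin{proof}
Take $v$ primitive in $\ZZ^3$. At a prime $z$ of norm $p$, its coordinate $u_3$ has valuation $2k$, where $k$ is maximal with $v\equiv z\bmod p^k$ on $C$. Then $\|g_z^{-j}v\|_p=p^{j-2\min(j,k)}$. Write $\fa=\fd\fe$, where $\fd$ has the exponents $\min(j,k)$. We obtain
\begin{equation}\label{eq:lambda}
\lambda_{d_sg_\fa}(v)=|d_s^{-1}v|\,N\fe/N\fd .
\end{equation}
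If this is below $B^{-\eps}$, then $|d_s^{-1}v|\le B$ and $1/N\fa<B^{-\eps}|d_s^{-1}v|^{-1}(N\fe)^{-2}$. Fix an integral form whose zero set on $C$ is $Z$. For $v\notin Z$, its value at $v$ is a nonzero multiple of $N\fd$ of size $B^{O(1)}$. So $v$ determines $\fd$ up to $B^{o(1)}$ choices. Moreover $|d_s^{-1}v|\gg1$, and~\eqref{eq:spacing} gives $\sum_v|d_s^{-1}v|^{-1}\ll\log B$. The sum over $\fe$ converges.
\end{proof}

\begin{prop}\label{prop:total}
For admissible $F$,
\[
\sum_\fa\int\Theta_{F_{R_\fa}\otimes1_{\Ms_{\fc(\fa)}}}(d_sg_\fa)\,ds=(\alpha\,\sigma(F)\,c_m+o(1))B(\log B)^r .
\]
\end{prop}
\begin{proof}
Put $t_i=t_i(\fa)$ for $i\in I$, and $t_1=s/\log B$ in case 2. Then $R_\fa\asymp B^{1-\sum_{i\in I}t_i}$. If $n_i=1$, formula~\eqref{eq:lambda} gives
\[
R_\fa\lambda_{d_sg_\fa}(Z_i)\asymp B^{1-2t_i}\ \text{ in case 1},\qquad R_\fa\lambda_{d_sg_\fa}(Z_i)\asymp B^{1+t_1-2t_i}\ \text{ in case 2}.
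\]
These exponents are the linear functions defining $\Pi_1$ and $\Pi_2$. By Lemma~\ref{lem:packing}, the integrand is always $O(R_\fa)$, and it vanishes unless all exponents are at least $-O(1/\log B)$. By Lemma~\ref{lem:sums}, the terms in which one of them is below $2\eps$ contribute $O(\eps B(\log B)^r)$. The terms with $N\fc(\fa)>T_1$, and those in Lemma~\ref{lem:cusp}, are negligible.

For the remaining terms, $R_\fa/h(d_sg_\fa)\gg B^\eps$, and the level is at most $T_1^3=B^{o(1)}$. By Proposition~\ref{prop:count} and~\eqref{eq:flat}, the integrand is $(\varrho(\fa)\sigma(F)+o(1))R_\fa$. Sum this by Lemma~\ref{lem:sums} and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in cases 1 and 2]
In case 1, let $F(x)=f(x:0)$ on the part of the cone with $\|(x,0)\|_\infty\le1$, and $F=0$ on the rest of the cone. Then $\sigma(F)=\int f\,d\tau_\infty$. There are admissible $F^\pm$, with $\sigma(F^\pm)$ arbitrarily close to $\sigma(F)$, such that $F^-_R\le f1_{\Rs(R)}\le F^+_R$ for large $R$. The terms with bounded $R_\fa$ are negligible, so Lemma~\ref{lem:param} and Proposition~\ref{prop:total} give~\eqref{eq:goal}.

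In case 2, the points with $|x_3|>\eps R_\fa$ contribute $O_\eps(R_\fa)$ for each $\fa$, which is negligible. The others satisfy $H_\infty(x)=\|(x_2,0,0)\|_\infty+O(\eps R_\fa+1)$. For large $R_\fa$, they are close to $Z_1$ in $X(\RR)$ unless $|x_2|\le\sqrt\eps R_\fa$. On these points, $f1_{\Rs(R)}$ therefore lies between functions $\int F^\pm_R(d_s^{-1}x)\,ds$, where the admissible functions $F^\pm$ approximate
\[
F=f(Z_1)\cdot1\{\|(x_2,0,0)\|_\infty\le1,\ e^{-1}<|x_3|\le1\}
\]
on the cone. Since $|\omega|=dx_2\,dx_3/|x_3|$, we have $\sigma(F)=4f(Z_1)/\|(1,0,0)\|_\infty$. Again~\eqref{eq:goal} follows.
\end{proof}

\section{Equidistribution of neighbors}\label{sec:neighbors}

We turn to case 3, so $G(\RR)$ and $[G]$ are compact. When all $\Phi_\fc$ are equal, the next theorem says that the lattices $g_\fa\ZZ^3$, with their orientation in $\RR^3$, equidistribute up to spinor characters.

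\begin{theorem}\label{thm:hooley}
Let $q$ be definite and $n\ge3$. For each $\fc\in\fA$, let $\Phi_\fc\in L^2_0$ be real, invariant under $K(\fc)$, bounded by $1$, and $1$-Lipschitz along $G(\RR)$. Then
\[
\sum_{N\fa\le Y}\Phi_{\fc(\fa)}(g_\fa)=o(A(B))
\]
as $B\to\infty$, uniformly in $Y\le B$ and in the family $(\Phi_\fc)$.
\end{theorem}
\begin{proof}
Fix $\eps,\eta\in(0,1/10)$. Order the $Z_i$ so that $n_1$ is maximal. As $C(\RR)=\emptyset$, either $n_1\ge3$, or $n_1=2$ and $r\ge2$. We use the standard upper bound for nonnegative multiplicative functions~\cite[Theorem~01]{HT} in the following form. For a set $\mathcal P$ of primes $z$ of norm at most $B$,
\begin{equation}\label{eq:HR}
\#\{\fa\mid N\fa\le B,\ \fa\text{ has no factor in }\mathcal P\}\ll A(B)\exp\Bigl(-\sum_{z\in\mathcal P}\frac1{Nz}\Bigr).
\end{equation}

\emph{Step 1: extracting a small prime.} Let $\Qs$ be the set of $z$ with $T_0<Nz\le T_1$, and let $\omega_\Qs(\fb)$ count the factors of $\fb$ in $\Qs$. Give each pair $(\fb,z)\in\fA\times\Qs$ with $N\fb\,Nz\le Y$ the weight $(1+\omega_\Qs(\fb))^{-1}$. Pairs and elements whose norm is divisible by the square of a prime $p>T_0$ number $\ll B(\log B)^{O(1)}/T_0$. Apart from these, every $\fa$ with $\omega_\Qs(\fa)\ge1$ receives total weight $1$ from its factorizations $\fa=\fb z$. By~\eqref{eq:HR}, only $o(A(B))$ elements have $\omega_\Qs(\fa)=0$.

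Call $\fb$ \emph{typical} if
\begin{enumerate}
\item[(i)] $N\fc(\fb)\le T_1$;
\item[(ii)] some prime of $Z_1$ with norm in $(B^{\eta^2},B^\eta]$ divides $\fb$ exactly once;
\item[(iii)] $n_1\ge3$, or $\fb$ has a prime factor outside $Z_1$ of norm greater than $B^{2\eta}$.
\end{enumerate}
These conditions ignore factors in $\Qs$. By Lemma~\ref{lem:sums},~\eqref{eq:HR} and Mertens's theorem for the $K_i$, the pairs with atypical $\fb$ have total weight $\ll(\eta+o(1))A(B)$.

Split $\Qs$ into $n$ sequences with strictly increasing norms. Cut each into consecutive blocks $J$ of length $M=\lfloor(\log B)^{1/4}\rfloor$, and let $Q_J$ be the largest norm in $J$. For a given $\fb$, the permitted $z$ form complete blocks, apart from at most $nM$ of them. The latter have total weight $\ll MA(B/T_0)=o(A(B))$. Put
\[
F_{\fc,J}(y)=\frac1M\sum_{z\in J}\Phi_\fc(yg_z).
\]
Our sum is then $\ll(\eps+\eta+o(1))A(B)+M\sum_JE_J$, where $E_J$ is the number of typical $\fb$ with $N\fb\le B/Q_J$ and $|F_{\fc(\fb),J}(g_\fb)|>2\eps$. Since $\sum_JM/Q_J\ll\log\log B$, it suffices to show
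\begin{equation}\label{eq:EJ}
E_J\ll\delta^{1/2}(\log B)^{r+1}B/Q_J,\qquad\delta=\exp(-c_\eps(\log B)^{1/4}),
\end{equation}
for some $c_\eps>0$. Implied constants may now depend on $\eps$ and $\eta$.

\emph{Step 2: large deviations.} Fix $J$, and fix $\fc=\fc(\fb)$ with $N\fc\le T_1$. Write $F=F_{\fc,J}$ and $\mathcal E=\{|F|>\eps\}\subset[G]$. For fixed $y$ and uniformly random $k\in\prod_{z\in J}G(\ZZ_{Nz})$, the variables $\Phi_\fc(ykg_z)$ are independent, with means $T_{Nz}\Phi_\fc(y)$. By Hoeffding's inequality, $F(yk)$ differs from $M^{-1}\sum_zT_{Nz}\Phi_\fc(y)$ by more than $\eps/2$ with probability at most $2e^{-M\eps^2/8}$. By (S1), this last function has $L^2$-norm at most $2T_0^{-1/4}$. Hence $\vol\mathcal E\ll\delta$.

\emph{Step 3: few neighbors are bad.} The function $F$ is invariant under $K'=K(\fc\prod_{z\in J}z)$, whose index is at most $T_1^{3M+3}=B^{o(1)}$. Let $\Ns$ be the product of $K'$ with the ball of radius $\eps/2$ in $G(\RR)$. By~\eqref{eq:class}, $[G]$ is covered by $B^{o(1)}$ \emph{cells} $y\Ns$, each of volume at least $B^{-o(1)}$. Here $y$ lies in a fixed compact subset of $G(\RR)G(\QQ_\Sigma)K^\Sigma$, and $y_p=1$ for $p>T_1$.

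Fix a cell and a prime $z$ of norm $p>B^{\eta^2}$. For $k\in G(\ZZ_p)$, the coset $kg_zG(\ZZ_p)$ depends only on $u=kz\in C(\FF_p)$, and these are the $p+1$ cosets defining $T_p$. Call $u$ \emph{bad} if $|F(ykg_z)|>3\eps/2$. The proportion of bad $u$ is at most $T_p1_{\mathcal E}(y')$ for every $y'$ in the cell.

The spinor norms of $K'$ include all units at primes outside $\Sigma$. So only $O(1)$ characters are $K'$-invariant, and $1_{\mathcal E}^\flat\ll\vol\mathcal E$ pointwise. Averaging over the cell and applying (S1) to $1_{\mathcal E}-1_{\mathcal E}^\flat$, we find that the proportion of bad $u$ is
\begin{equation}\label{eq:bad}
\ll\delta+p^{-1/4}B^{o(1)}\ll\delta .
\end{equation}

\emph{Step 4: collisions.} By (ii), each $\fb$ counted by $E_J$ can be written as $\fd z$. Here $z$ is a prime of $Z_1$ whose norm $p\nmid N\fd$ lies in a dyadic interval $(P,2P]$ with $B^{\eta^2}\le P\le B^\eta$. The element $\fd$ satisfies (i), (iii) and $N\fd\le Y'=B/(PQ_J)$.

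Fix $P$. Sort these $\fd$ into $B^{o(1)}$ classes $\Cs$, according to $\fc(\fd)$ and to a cell containing $g_\fd$. Within a class, write $g_\fd=\gamma_\fd yk_\fd$ with $\gamma_\fd\in G(\QQ)$ and $k_\fd\in\Ns$. The matrix $\gamma_\fd$ has bounded real entries and denominator $O(N\fd)$. For $p\nmid N\fd$, the $p$-component of $k_\fd$ is $\gamma_\fd^{-1}$. So $|F(g_\fd g_z)|>2\eps$ implies that $\gamma_\fd^{-1}z\in C(\FF_p)$ is bad. Let $r_z(u)$ count the $\fd\in\Cs$ with $p\nmid N\fd$ and $\gamma_\fd^{-1}z=u$.

If $\fd$ and $\fd'$ give the same $u$, then the prime $z$ of $K_1$ divides the cross product
\[
\gamma_\fd^{-1}z_1\times\gamma_{\fd'}^{-1}z_1\in K_1^3 .
\]
This vector has height $B^{O(1)}$. If it is nonzero, it has $O(\log B)$ prime divisors.

Suppose that it vanishes. Then $\gamma_{\fd'}\gamma_\fd^{-1}$ fixes every geometric point of $Z_1$. If $n_1\ge3$, this forces $\gamma_\fd=\gamma_{\fd'}$. Then $g_\fd K^\Sigma=g_{\fd'}K^\Sigma$, so $\fd=\fd'$. If $n_1=2$, it forces $\gamma_\fd^{-1}x'=\gamma_{\fd'}^{-1}x'$ for a primitive $x'\in\ZZ^3$ orthogonal to $Z_1$. At a prime of $Z_1$, the vector $x'$ has $u_3=0$ and $u_2$ a unit. At any other prime, its coordinate $u_3$ is a unit. Therefore
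\[
\prod_{p\notin\Sigma}\|\gamma_\fd^{-1}x'\|_p=\prod_{p\notin\Sigma}\|g_\fd^{-1}x'\|_p=N\fd/N_1\fd,
\]
and $N\fd'/N_1\fd'=N\fd/N_1\fd>B^{2\eta}$ by (iii). In either situation, each $\fd$ has $O(Y'B^{-3\eta/2})$ such partners $\fd'$. It follows that
\[
\sum_{P<Nz\le2P}\ \sum_ur_z(u)^2\ll|\Cs|^2\log B+|\Cs|\,Y'B^{-\eta/2}.
\]
By Cauchy--Schwarz and~\eqref{eq:bad},
\[
\sum_{P<Nz\le2P}\ \sum_{u\text{ bad}}r_z(u)\ll P\delta^{1/2}\bigl(|\Cs|\log B+Y'B^{-\eta/5}\bigr).
\]
We have $\sum|\Cs|\le A(Y')\ll Y'(\log B)^{r-1}$. Summing over the classes and over $P$ gives~\eqref{eq:EJ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in case 3]
Let $F$ be smooth on the compact set $V(\RR)$. By Lemma~\ref{lem:packing}, a fixed multiple of $\Theta_{F\otimes1_{\Ms_\fc}}-\Theta^\flat_{F\otimes1_{\Ms_\fc}}$ satisfies the hypotheses of Theorem~\ref{thm:hooley}. Together with~\eqref{eq:flat} and Lemma~\ref{lem:sums}, this gives
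\[
\sum_{N\fa\le Y}\Theta_{F\otimes1_{\Ms_{\fc(\fa)}}}(g_\fa)=\Bigl(\frac{mc_m}{(r-1)!}\int F|\omega|+o(1)\Bigr)Y(\log Y)^{r-1}
\]
for $B\ll Y\le B$. Approximate $f$ by smooth functions, and use a partition of unity on whose pieces $H_\infty$ is nearly constant. Taking $Y$ close to $B/(mH_\infty)$ on each piece, we obtain~\eqref{eq:goal} from Lemma~\ref{lem:param}.
\end{proof}

\section{The leading constant}\label{sec:constant}

By Lemma~\ref{lem:pairs}, the $E_i$ with $i\in I$ form a basis of $\Pic U$. So $b=\rk\Pic U+|A|$, as expected.

\begin{lemma}\label{lem:cone}
The cone $\Eff S$ is generated by $\tC$, the $E_i$, and the classes $\ell-2E_i$ with $n_i=1$. The constant $\alpha$ is the expected one.
\end{lemma}
\begin{proof}
For small $\eps>0$, the class $-K_S-(1-\eps)\tC=\ell+\eps\tC$ is ample by Nakai's criterion. The geometric Picard rank is at least $3$, so the cone theorem shows that the geometric effective cone is generated by the curves in Lemma~\ref{lem:pairs}. The Galois average of the strict transform of a line through a point of $Z_i$ is proportional to $n_i\ell-2E_i$. For $n_i\ge2$, this is $(n_i-2)\ell+2\tC+2\sum_{j\ne i}E_j$, which is redundant.

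Use the coordinates $t_i=\langle t,E_i\rangle$. On the hyperplane defining $\alpha$, we have $\langle t,\ell\rangle=1$ in case 1 and $\langle t,\ell\rangle=1+t_1$ in case 2. This yields $\Pi_1$ and $\Pi_2$. In case 3, $\Eff U$ is generated by the $E_i$, and $\ell$ restricts to $\sum E_i$. This yields a simplex of volume $1/(r-1)!$.
\end{proof}

\begin{lemma}\label{lem:tamagawa}
The measures $\tau_\fin$ and $\tau_\infty$ are the expected ones.
\end{lemma}
\begin{proof}
On $S$, the divisor of $\omega$ is $-2\tC-\sum E_i$. Hence $\omega\otimes1_D$ can be identified with the inverse of the section $w$ of $-K_S-D$, which has norm $1/H_v$. The local Tamagawa measures of the pair are therefore $|\omega|_v/H_v$. The $L$-function of $\Pic U_{\overline\QQ}$ is $L(s,\chi)\prod_{i\in I}\zeta_{K_i}(s)$. By~\eqref{eq:taup} and the prime ideal theorem, regularizing with it gives the ordered product $\tau_\fin$.

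In case 3, the stratum is $U(\RR)=V(\RR)$, and nothing more is needed. In case 1, the normalized residue measure is the coefficient of $\log R$ in $\int_{H_\infty\le R}f|\omega|/H_\infty$, which is our limit. In case 2, the functions $1/x_2$ and $x_3/x_2$ are local equations of $\tC$ and $E_1$ at their intersection. There $dx_2\,dx_3/(|x_3|H_\infty)$ has residue $1/\|(1,0,0)\|_\infty$, which is multiplied by $2^2$.
\end{proof}

\begin{lemma}\label{lem:brauer}
We have $|\mathfrak B|=\beta$. The Brauer--Manin set of $\mathfrak B$ is the product of $\Omega'$ with the real points of the stratum.
\end{lemma}
\begin{proof}
By~\cite[\S\S5.6, 5.8]{CTX}, the group $\Br V/\Br\QQ$ has order $2$ and is generated by the quaternion algebra $(\Delta,2+2\langle x,o\rangle)$, whose local invariants are the $\psi_v$. The second entry has a simple pole along $\tC$. It also has a simple pole along $E_i$, unless $o$ is orthogonal to $Z_i$, in which case $\sqrt\Delta\in K_i$. Computing residues, we see that the class extends to $U$ if and only if $\sqrt\Delta\in K_i$ for all $i\in I$. In cases 1 and 2, it extends across $D_\RR$ if and only if $\Delta>0$. When $\beta=2$, we have $\psi_\infty=1$.
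\end{proof}

Together with Lemma~\ref{lem:quartic}, these three lemmas prove Theorem~\ref{thm:abstract}.

\end{document}
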